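# Global simultaneous uniformization for Anosov quotients of complex projective space

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Can a space of Anosov representations in a Lie group of higher rank be a Teichmüller space in the literal sense, parameterizing *all* complex structures in a deformation class on a closed manifold? We show that it can.

The model case is classical. Let $S$ be a closed oriented surface of genus at least two, and let $\Gamma=\pi_1S$. A quasi-Fuchsian representation $\Gamma\to\mathrm{PSL}_2\mathbb C$ acts cocompactly on the complement of a Jordan curve in $\mathbb P^1$, and the quotient is a complex structure on $S\sqcup\bar S$. Bers [Be1] proved that each point of the Teichmüller space of $S\sqcup \bar S$ comes from exactly one conjugacy class of such representations. His proof rests on the measurable Riemann mapping theorem, which is special to dimension one.

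Now put $V=\mathbb C^{2n}$, $X=\mathbb P(V)$ and $G=\mathrm{PSL}(V)$. Let $\mathcal A\subset\mathrm{Hom}(\Gamma,G)$ be the set of representations that are Anosov with respect to the stabilizer of an $n$-plane. Each $\rho\in\mathcal A$ has a limit curve $\xi:\partial\Gamma\to\mathrm{Gr}_n(V)$. By Guichard–Wienhard [GW] and Kapovich–Leeb–Porti [KLP],
$$W_\rho=\rho(\Gamma)\backslash\Omega_\rho,\qquad \Omega_\rho=X-\bigcup_{x\in\partial\Gamma}\mathbb P(\xi(x)),$$
is a compact complex manifold. For $n=1$ it is Bers' pair of Riemann surfaces. The component of $\mathcal A$ containing the Hitchin representations is the *quasi-Hitchin component*.

Dumas and Sanders studied the complex geometry of such quotients, in all flag varieties, in [DS1]. In [DS2] they proved a local version of Bers' theorem for representations whose limit sets have small Hausdorff dimension, and they asked whether a global version holds for surface groups [DS2, §1.1]. Our main result is the following.

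**Theorem A.** *Let $n\ge3$, and consider a holomorphic family of compact complex manifolds over a connected base. If one fiber is biholomorphic to $W_\rho$ with $\rho\in\mathcal A$, then every fiber is biholomorphic to $W_{\rho'}$ for some $\rho'$ in the same component of $\mathcal A$.*

There is no hypothesis on the size of the limit set, on the Zariski closure of $\rho$, or on the existence of special metrics on the fibers.

A *marking* of a manifold $M$ is a principal $\Gamma$-covering $\tilde M\to M$, and a marked isomorphism is an equivariant isomorphism of coverings. Thus $W_\rho$ is marked by $\Omega_\rho$. Let $\mathcal T(M)$ be the space of all complex structures on $M$, with the $C^\infty$ topology, modulo marked diffeomorphisms.

**Theorem B (Simultaneous uniformization).** *Let $n\geq 3$, let $\mathcal A_0$ be a component of $\mathcal A$, and let $M$ be the marked smooth manifold underlying $W_\rho$ for $\rho\in\mathcal A_0$. Then:*

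1. *The map $\rho\mapsto W_\rho$ is a homeomorphism from $\mathcal A_0/G$ onto a connected component of $\mathcal T(M)$.*
2. *Every holomorphic deformation of $W_\rho$ is locally induced by a holomorphic deformation of $\rho$.*
3. *The marked isomorphisms $W_\rho\to W_{\rho'}$ are the elements of $G$ conjugating $\rho$ to $\rho'$.*

In Bers' theorem the Fuchsian groups correspond to the complex structures that are isomorphic to their conjugates. In the same way we obtain a description of the Hitchin component by complex structures alone.

**Corollary C.** *Let $n\ge3$ and let $M$ be associated to the quasi-Hitchin component. Then $\rho\mapsto W_\rho$ identifies the Hitchin component of $\mathrm{PSL}_{2n}\mathbb R$ with a connected component of the fixed set of the involution $J\mapsto-J$ of $\mathcal T(M)$.*

Dumas and Sanders posed their question for arbitrary flag varieties, and in that generality the answer is negative. Let $\mathcal F$ be a variety of flags in $V$ consisting of a line and at least one larger proper subspace, for instance the full flag variety. Let $W^{\mathcal F}_\rho$ be the quotient of the preimage of $\Omega_\rho$ in $\mathcal F$.

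**Theorem D.** *Let $n\ge2$ and let $\rho$ be $G$-Fuchsian. There is a holomorphic family over $\mathbb C$ whose nonzero fibers are all biholomorphic to $W_\rho^{\mathcal F}$, and whose central fiber is not covered by a domain in any flag variety.*

### 1.1 Earlier work and the role of the hypotheses

The closest earlier result is [DS2], which embeds a neighborhood of the Hitchin and $G$-quasi-Fuchsian loci as an open subset of Teichmüller space. For compact quotients of $\mathrm{SL}_2\mathbb C$, Ghys [Gh] and Jamin [Ja] proved analogous openness theorems, and Tholozan [Th] proved a closedness theorem within the space of locally homogeneous structures. The topology of quasi-Hitchin quotients, including the fibration conjecture of [DS1], is treated in [ADL] and [AMTW].

The main point here is closedness among all complex structures. A limit of the manifolds $W_\rho$ has no a priori geometric structure, and no Kähler metric is available to control it. For the trivial group, the corresponding statement is Siu's theorem that a smooth limit of projective spaces is a projective space [Si]. We take from Siu, and from Hwang [Hw], the idea of studying limits of vector fields and $\mathbb C^*$-actions. In our setting these fields live on a noncompact covering, and their trajectories may escape to infinity in the limit. We rule this out by a length–area estimate in the spirit of Bers' inequality [Be2].

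The hypothesis $n\ge3$ enters through the vanishing of $H^1(\Omega_\rho,T)$, and we do not settle the case $n=2$. We also note that [DS2] defines Teichmüller space using isotopy, whereas we use the marking by $\Gamma$. With either convention, every structure in the component of $W_\rho$ is an Anosov quotient. We do not decide whether the two conventions give the same component.

### 1.2 An example

Let $V$ be the space of binary forms of degree $2n-1$, and let $\Gamma$ act through a quasi-Fuchsian representation. Such a $\rho$ is called $G$-quasi-Fuchsian, or $G$-Fuchsian if the representation is Fuchsian. Here $\xi(x)$ consists of the forms vanishing to order at least $n$ at the limit point $x$. The quotient of the part of the rational normal curve lying in $\Omega_\rho$ is Bers' pair of surfaces. In this sense Theorem B extends Bers' parameterization.

### 1.3 Outline

Section 2 fixes notation and states the results we quote. Section 3 proves the local statements, without Hausdorff dimension assumptions. Section 4 contains the length–area estimate. Section 5, the core of the paper, treats a family over a disc that is uniformized away from the center. Theorems A and B are deduced in Section 6, and Corollary C and Theorem D in Section 7.

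## 2. Anosov representations and families

Throughout, $n\ge2$ and $N=2n-1=\dim X$.

### 2.1 Anosov representations

Realize $\Gamma$ as a cocompact Fuchsian group acting on the unit disc $\mathbb D$, with center $o$, and put $|\gamma|=d(o,\gamma o)$. Write $\sigma_1\ge\dots\ge\sigma_{2n}$ for the singular values of a lift to $\mathrm{SL}(V)$. Then $\rho\in\mathcal A$ if and only if there are $c,C>0$ with
$$\log\frac{\sigma_n}{\sigma_{n+1}}(\rho(\gamma))\ge c|\gamma|-C\qquad(\gamma\in\Gamma).\tag{2.1}$$
We use the following facts; see [La], [GW], [KLP], [BPS] and [DS2].

**(A1)** The set $\mathcal A$ is open. The equivariant limit curve $\xi_\rho:\partial\mathbb D\to\mathrm{Gr}_n(V)$ takes distinct points to complementary subspaces, and $\xi_\rho(x)$ is continuous in $(\rho,x)$. We write $\Phi_x=\mathbb P(\xi_\rho(x))$ and $\Lambda_\rho=\bigsqcup_x\Phi_x$.

**(A2)** For $\gamma\ne1$, the eigenvalues of $\rho(\gamma)$, ordered by decreasing modulus, satisfy $|\lambda_n|>|\lambda_{n+1}|$. The first $n$ are the eigenvalues on $\xi(\gamma^+)$, and the last $n$ are those on $\xi(\gamma^-)$. If $\gamma_ko\to x\in\partial\mathbb D$ and $K\subset\Omega_\rho$ is compact, then the sets $\rho(\gamma_k)K$ accumulate only on $\Phi_x$.

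**(A3)** The action on $\Omega_\rho$ is free, properly discontinuous and cocompact. The quotient of $\{(z,\rho):z\in\Omega_\rho\}$ is a holomorphic family over $\mathcal A$, the *Anosov family*.

We omit the subscript $\rho$ when it is clear.

**Lemma 2.1.** *The domain $\Omega$ is nonempty and connected, $H_1(\Omega,\mathbb Z)=0$, and $H_{2n-2}(\Omega,\mathbb Z)\to H_{2n-2}(X,\mathbb Z)$ is onto.*

*Proof.* The set $\Lambda$ is a $\mathbb P^{n-1}$-bundle over a circle, so it has dimension $2n-1$. By duality, $H_j(X,\Omega)\cong H^{4n-2-j}(\Lambda)=0$ for $j\le2n-2$. ∎

### 2.2 Families

A *family* is a proper holomorphic submersion $\mathcal W\to B$ of complex spaces. It is smoothly locally trivial. A marking of a family is a principal $\Gamma$-covering $\tilde{\mathcal W}\to\mathcal W$. Over a disc $\Delta\subset\mathbb C$, a marking of one fiber extends to the family. A marked complex manifold is *uniformized* if it is isomorphic, as such, to some $W_\rho$.

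We quote four standard results.

**(K)** (Kuranishi [Ku].) A compact complex manifold $W$ has a deformation $\mathcal K\to(B,0)$ from which every deformation is locally pulled back, by a map whose differential at the base point is unique. Given a neighborhood of $0$, every complex structure sufficiently close to that of $W$ is isotopic to the structure of a fiber over this neighborhood.

**(G)** (Grauert; see [BS, Ch. III].) Let $E$ be a vector bundle on a family over $B$. Locally on $B$ there is a holomorphic matrix $\delta$ whose kernel is the direct image of $E$, compatibly with every base change. In particular $H^0(W_b,E)=\ker\delta(b)$. Hence the sets $\{b:h^0(W_b,E)\ge r\}$ are analytic, and if $B$ is reduced and $h^0$ is constant, the spaces of sections form a holomorphic vector bundle.

**(F)** (Gabrielov; see [BM, Thm. 3.14].) The fibers of a compact semianalytic subset of $\mathbb R^a\times\mathbb R^b$ over $\mathbb R^b$ have a bounded number of connected components.

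**(T)** ([Pr], [RS].) Suppose that a sequence of representations of $\Gamma$ in $\mathrm{SL}_d\mathbb C$ or $\mathrm{SL}_d\mathbb R$ has bounded trace on each element. Then, after conjugation in that group, it has a convergent subsequence.

### 2.3 Projective connections

A *projective connection* on a complex $N$-manifold is given locally by holomorphic torsion-free connections, two of which are identified when they have the same unparameterized geodesics [KO]. Local projective connections form a torsor under the trace-free part $\mathcal P$ of $\mathrm{Sym}^2T^*\otimes T$. Since $N\ge3$, a projective connection is locally isomorphic to that of $X$ exactly when its Weyl tensor vanishes. It then has a developing map from the universal cover to $X$. This map is obtained by integrating a flat linear connection, so it can be chosen to depend holomorphically on parameters.

Bochner's vanishing theorem for the Fubini–Study metric gives $H^0(X,\mathcal P)=0$.

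## 3. Local uniformization

### 3.1 Extension across the limit set

The next result replaces the Hausdorff measure hypotheses of [DS1] and [DS2] by the topological dimension of the circle.

**Theorem 3.1.** *For every $\rho\in\mathcal A$ and every holomorphic vector bundle $E$ on $X$, the restriction $H^q(X,E)\to H^q(\Omega,E)$ is onto for $q\le n-2$.*

*Proof.* Let $E'=E^*\otimes K_X$. For compact $Y\subset X$, let $H^j(Y)$ be the direct limit of $H^j(U,E')$ over neighborhoods $U$ of $Y$. There is an exact sequence
$$H^{j-1}(\Lambda)\to H^j_c(\Omega,E')\to H^j(X,E').\tag{3.1}$$

*Step 1: the cohomology of $\Lambda$.* Given distinct $x,y,x'\in\partial\mathbb D$, choose coordinates $(z,w)\in\mathbb C^n\times\mathbb C^n$ on $V$ with
$$\xi(x)=\{w=0\},\qquad\xi(y)=\{w=z\},\qquad\xi(x')=\{z=0\}.$$
Then $X-\Phi_{x'}$ is a vector bundle over $\Phi_x$. Call an $E'$-valued form *special* if, in the affine charts $z_i=1$, it is $\sum_I\varphi_I(z,w)\,d\bar z_I$ with each $\varphi_I$ smooth and holomorphic in $w$. By the Dolbeault lemma with parameters, germs of special forms along $\Phi_x$ give a fine resolution of the sheaf of germs of sections of $E'$ along $\Phi_x$. Hence $H^j(\Phi_x)=0$ for $j\ge n$, and every class in $H^{n-1}(\Phi_x)$ has a special representative. All special $(0,n-1)$-forms are $\bar\partial$-closed.

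The Leray spectral sequence of $\Lambda\to\partial\mathbb D$ now gives $H^j(\Lambda)=0$ for $j>n$. It also gives $H^n(\Lambda)=H^1(\partial\mathbb D,\mathcal H)$, where $\mathcal H$ has stalks $H^{n-1}(\Phi_x)$. Compute this group using covers by arcs. It is spanned by the classes $\delta_x(h)$ of cocycles supported on a single overlap, which contains $x$, and having germ $h\in H^{n-1}(\Phi_x)$ there. If $h$ is defined over an arc containing $x$ and $y$, then $\delta_x(h)=\delta_y(h)$.

*Step 2: residues vanish.* Let $\alpha$ be a $\bar\partial$-closed $E$-valued $(0,q)$-form on $\Omega$. It defines a functional on $H_c^{N-q}(\Omega,E')$. We claim that this functional kills the image of $H^{N-q-1}(\Lambda)$. For $q<n-2$ that group is zero, so let $q=n-2$.

Let $r_x(h)$ be the value of the functional on the image of $\delta_x(h)$. Both $\delta_x$ and the connecting map in (3.1) are given on forms by multiplication by $\bar\partial$ of a cutoff function. Thus, for $h$ defined on a fixed neighborhood $O$ of $\Phi_x$, we have $r_x(h)=\int\alpha\wedge\eta\wedge h$ for a fixed smooth form $\eta$ with compact support in $O\cap\Omega$. In particular, $r_x$ is continuous under uniform convergence near $\Phi_x$.

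Let $h$ be special. By a partition of unity we may assume that it is supported over a compact subset of one affine chart of $\Phi_x$, say $z_1=1$. Trivialize $E'$ over the chart $z_1=1$ of $X$. In this chart $w_1=0$ on $\Phi_x$ and $w_1=1$ on $\Phi_y$. Approximate $h$ by its Taylor polynomials in $w$. Multiply these by polynomials in $w_1$ which, by Runge's theorem, are sufficiently close to $1$ on $|w_1|\le\frac13$ and to $0$ on $|w_1-1|\le\frac13$. We obtain special forms $h_k$ on all of $X-\Phi_{x'}$ that converge uniformly to $h$ near $\Phi_x$ and to $0$ near $\Phi_y$. Therefore
$$r_x(h)=\lim r_x(h_k)=\lim r_y(h_k)=0 .$$

*Step 3: duality.* By (3.1) and Serre duality on $X$, some $\bar\partial$-closed form $\alpha'$ on $X$ defines the same functional as $\alpha$. By the Hahn–Banach theorem, $\alpha-\alpha'$ lies in the closure of the exact forms on $\Omega$. This finishes the case $q=0$. For $q\geq 1$, the space $H_c^{N-q+1}(\Omega,E')$ is finite-dimensional by (3.1), because $N-q>n$. By the closed range criterion in Serre duality [Lau], the exact $(0,q)$-forms on $\Omega$ then form a closed subspace. So $\alpha-\alpha'$ is exact. ∎

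**Corollary 3.2.** *Holomorphic functions on $\Omega$ are constant, $H^0(\Omega,T)=\mathfrak{sl}(V)$, and $H^0(\Omega,\mathcal P)=0$. Every local biholomorphism $\Omega\to X$ is the restriction of an element of $G$. If $n\ge3$, then $H^1(\Omega,T)=0$.*

*Proof.* The cohomological statements follow from those for $X$. In particular, $\Omega$ has only one projective connection. A local biholomorphism to $X$ therefore preserves projective connections and is locally given by elements of $G$. Since $\Omega$ is connected, it is given by one element. ∎

### 3.2 Completeness

**Theorem 3.3.** *If $n\ge3$, every deformation of $W_\rho$ is locally a pullback of the Anosov family.*

*Proof.* We argue order by order, as in [Gh] and [Ja]. Let $\mathcal K\to(B,0)$ be the Kuranishi family of $W_\rho$, and let $c:(\mathcal A,\rho)\to(B,0)$ induce the Anosov family. Let $\mathcal K_m\to B_m$ be the restriction to the $m$-th infinitesimal neighborhood of $0$.

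The $\Gamma$-covering of $\mathcal K_m$ is an infinitesimal deformation of $\Omega$. Since $H^1(\Omega,T)=0$, these coverings can be identified with $\Omega\times B_m$, compatibly in $m$. We claim that each deck transformation is then given by a map $B_m\to G$. Indeed, if this holds to order $m-1$, lift the map to $B_m$. The discrepancy is a vector field on $\Omega$ with coefficients in the ideal of $B_{m-1}$ in $B_m$, and it can be absorbed because $H^0(\Omega,T)=\mathfrak{sl}(V)$.

We obtain a formal map $\hat s:(B,0)\to(\mathcal A,\rho)$ inducing $\mathcal K$ to all orders. By (K), $c\circ\hat s$ has the identity as its differential, so it is a formal automorphism. Thus $c$ has a formal section. By Artin's approximation theorem [Ar] it has a holomorphic section $s$. Then $\mathcal K=s^*c^*\mathcal K$ is a pullback of the Anosov family. ∎

## 4. Length–area estimates

### 4.1 Projection to the closed disc

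Let $M$ be a closed marked smooth manifold. Fix a Riemannian metric on $M$, a compact set $D\subset\tilde M$ with $\Gamma D=\tilde M$, and a smooth equivariant map $p:\tilde M\to\mathbb D$. The map $p$ is proper. Let $\mathbb D_R$ be the open hyperbolic ball of radius $R$ about $o$.

Given $\rho\in\mathcal A$ and an equivariant diffeomorphism $f:\tilde M\to\Omega_\rho$, define $\pi_f:X\to\overline{\mathbb D}$ by
$$\pi_f=p\circ f^{-1}\ \text{ on }\Omega_\rho,\qquad \pi_f(\Phi_x)=x .$$
This map is equivariant, and it is continuous by (A1) and (A2). For a holomorphic map $c:Q\to X$ from a plane domain, put
$$A_f(c)=\sup_{\gamma\in\Gamma}\int_{c^{-1}f(\gamma D)}|d(f^{-1}\circ c)|^2 .$$

**Lemma 4.1.** *Suppose that $A_f(c)<\infty$, and let $\psi=\pi_f\circ c$. Then $\psi$ is locally absolutely continuous on almost every horizontal and vertical line, and $d\psi=0$ almost everywhere on $c^{-1}(\Lambda_\rho)$. In the Euclidean metric on $\overline{\mathbb D}$,*
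$$\int_{\{\psi\notin\mathbb D_R\}}|d\psi|^2\le C\,A_f(c)\,e^{-R}\qquad(R\ge0),\tag{4.1}$$
*where $C$ does not depend on $\rho$, $f$, $c$ or $R$.*

*Proof.* On $\gamma D$, the Euclidean norm of $dp$ is $O(e^{-|\gamma|})$. The number of $\gamma$ with $|\gamma|\le R$ is $O(e^R)$, so $\sum_{|\gamma|\ge R}e^{-2|\gamma|}=O(e^{-R})$. This proves (4.1) for the part of the integral outside the closed set $Z=c^{-1}(\Lambda_\rho)$.

It remains to show that $Z$ is removable; compare [JS]. If $c(Q)$ lies in one $\Phi_x$, then $\psi$ is constant. Otherwise each $c^{-1}(\Phi_x)$ is countable. The $\sigma$-compact set
$$\{(\operatorname{Im}\zeta,\psi(\zeta)):\zeta\in Z\}\subset\mathbb R\times\partial\mathbb D$$
then has countable fibers over $\partial\mathbb D$, so it has measure zero. Hence, for almost every horizontal line $\ell$, the set $\psi(\ell\cap Z)$ has length zero. For almost every $\ell$, the derivative of $\psi$ is also square integrable on $\ell-Z$.

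Let $g$ be the real or imaginary part of $\psi$, and let $[a,b]\subset Q$ be a segment of such a line. By continuity,
$$|g(b)-g(a)|\le\operatorname{length}g([a,b])\le\int_{[a,b]-Z}|g'| .$$
So $g$ is absolutely continuous on these segments, and $g'=0$ almost everywhere on $\ell\cap Z$. Vertical lines are treated in the same way. ∎

### 4.2 Limits of developing maps

We next show that the Anosov constants cannot degenerate while the developing maps converge. For a different mechanism by which cocompactness gives Anosov estimates, see Kassel–Tholozan [KT].

**Theorem 4.2.** *Let $\rho_k\in\mathcal A$, and let $f_k:\tilde M\to\Omega_{\rho_k}$ be equivariant diffeomorphisms converging in $C^1_{\rm loc}$ to a local diffeomorphism $f:\tilde M\to X$. Then $\rho_k$ converges to some $\rho\in\mathcal A$, and $f$ is an equivariant diffeomorphism onto $\Omega_\rho$.*

*Proof.* Given $\gamma$, choose $N+2$ points of $\tilde M$ whose images under both $f$ and $f\circ\gamma$ are projective frames. Evaluating on them shows that $\rho_k(\gamma)$ converges. Call the limit representation $\rho$. Below, $k$ is large and constants are independent of $k$ and $\gamma$.

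The complex structures induced on $M$ converge, so their first Chern class is eventually constant. On $\tilde M$ this class is $2n$ times the pullback by $f_k$ of the hyperplane class. By Lemma 2.1, there is therefore a fixed $(2n-2)$-cycle in $\tilde M$ whose image under each $f_k$ is nonzero in $H_{2n-2}(X)$. Enlarge $D$ to contain this cycle. Then **$f_k(D)$ meets every linear $\mathbb P^n\subset X$**, since the complement of a $\mathbb P^n$ retracts to a $\mathbb P^{n-2}$.

The convergence of $f_k$ has two further consequences. First, there are $\varepsilon\in(0,1)$ and $R$ such that
$$\pi_{f_k}[z+e]\in\mathbb D_R\quad\text{whenever }[z]\in f_k(D),\ \|z\|=1,\ \|e\|\le\varepsilon.\tag{4.2}$$
Second, $df_k^{-1}$ is uniformly bounded on $f_k(D)$. Translates of lines are lines, and all lines have the same Fubini–Study area. Hence $A_{f_k}(c)\le C$ for every linear parameterization $c$ of a line.

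Fix $\gamma$ with $|\gamma|>2R+1$. Let $g\in\mathrm{SL}(V)$ lift $\rho_k(\gamma)$, with singular values $\sigma_i$. There are $(n+1)$-dimensional subspaces of $V$ on which $\|g^{-1}\|\le1/\sigma_{n+1}$ and $\|g\|\le\sigma_n$, respectively. Choose unit vectors $z$ and $w$ in them with $[z],[w]\in f_k(D)$, and set
$$c(a)=[z+a\,gw],\qquad\psi=\pi_{f_k}\circ c.$$
The points $[z]$ and $[gw]$ are distinct, since they project into the disjoint balls $\mathbb D_R$ and $\gamma\mathbb D_R$. By (4.2),
$$\psi(a)\in\mathbb D_R\ \text{ for }|a|\le\frac{\varepsilon}{\sigma_n},\qquad\psi(a)\in\gamma\mathbb D_R\ \text{ for }|a|\ge\frac1{\varepsilon\sigma_{n+1}}.\tag{4.3}$$

Use an upper half-plane coordinate $\tau$ in which $o=i$ and $\gamma o=e^{|\gamma|}i$, and let $u_0=\log|\tau|$. Put $L=|\gamma|-2R-1$. Let $u=\chi\circ u_0$, where $\chi$ is smooth, $0\le\chi'\le1$, $\chi=0$ on $(-\infty,R]$, and $\chi=L$ on $[|\gamma|-R,\infty)$. Then $u$ is smooth on $\overline{\mathbb D}$, and it equals $0$ on $\mathbb D_R$ and $L$ on $\gamma\mathbb D_R$.

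The hyperbolic norm of $du_0$ is $1/\cosh r$, where $r$ is the distance to the imaginary axis. It therefore varies by a bounded factor on each ball $\beta\mathbb D_R\supset p(\beta D)$, $\beta\in\Gamma$. These balls have bounded overlap, so
$$\sum_{\beta\in\Gamma}\ \sup_{\beta\mathbb D_R}|du|_{\rm hyp}^2\le C\int_{\{-R\le u_0\le|\gamma|+R\}}|du_0|^2=C\pi(|\gamma|+2R).$$
By Lemma 4.1, $u\circ\psi$ is a Sobolev function with Dirichlet integral at most $C'|\gamma|$. By (4.3), it changes by $L$ across a round annulus. Comparison with the harmonic function on that annulus gives
$$\frac{2\pi L^2}{\log(\sigma_n/\sigma_{n+1})+2\log(1/\varepsilon)}\le C'|\gamma| .$$
Thus the $\rho_k$ satisfy (2.1) with uniform constants, and $\rho\in\mathcal A$.

For each $m\in\tilde M$, the image under $f_k$ of any given neighborhood of $m$ eventually contains a fixed ball about $f(m)$. Hence $f$ is injective. Since $\Lambda_{\rho_k}\to\Lambda_\rho$, it also follows that $f(\tilde M)\subset\Omega_\rho$. The induced map $M\to W_\rho$ is open and has compact image, so it is onto. ∎

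## 5. Degenerating families

This section proves the following.

**Theorem 5.1.** *Let $n\ge3$, and let $\mathcal W\to\Delta$ be a marked family with $W_t$ uniformized for all $t\ne0$. Then $W_0$ is uniformized.*

We may shrink $\Delta$, or pull back by a nonconstant map $(\Delta,0)\to(\Delta,0)$. It suffices to construct
$$\text{a holomorphic map }\tilde{\mathcal W}\to X\text{ that is a local biholomorphism on every fiber.}\tag{5.1}$$
Indeed, for $t\neq0$, Corollary 3.2 shows that such a map is an equivariant biholomorphism of $\tilde W_t$ onto some $\Omega_{\rho_t}$. Theorem 4.2 then applies in a smooth trivialization $\mathcal W\cong M\times\Delta$. Since (5.1) does not mention the group, we may also replace $\Gamma$ by a subgroup of finite index.

### 5.1 Bounded holonomy

For $t\ne0$, the representation $\rho_t$ uniformizing $W_t$ is unique up to conjugacy by Corollary 3.2. By Theorem 3.3 it can locally be chosen holomorphic in $t$.

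**Lemma 5.2.** *For each $\gamma$, the eigenvalues of the lifts of $\rho_t(\gamma)$ to $\mathrm{SL}(V)$ stay bounded as $t\to0$.*

*Proof.* Let $\gamma\ne1$. By (A2),
$$\mu(t)=\frac{\lambda_{n+1}\cdots\lambda_{2n}}{\lambda_1\cdots\lambda_n}(\rho_t(\gamma))$$
is a holomorphic function on the punctured disc with $0<|\mu|<1$. So it extends across $0$.

Let $\omega_x$ span $\bigwedge^n\xi_{\rho_t}(x)$. For $x,y\in\partial\mathbb D-\{\gamma^\pm\}$, the cross ratio
$$b_t(x,y)=\frac{(\omega_{\gamma^+}\wedge\omega_y)(\omega_{\gamma^-}\wedge\omega_x)}{(\omega_{\gamma^+}\wedge\omega_x)(\omega_{\gamma^-}\wedge\omega_y)}\in\mathbb C^*$$
is independent of all choices and continuous in $(t,x,y)$. We have $b_t(x,\gamma x)=\mu(t)$ and $b_t(x,x)=1$. The points $x$ and $\gamma x$ lie in the same component of $\partial\mathbb D-\{\gamma^\pm\}$. Hence $\mu$ has winding number zero around $t=0$, and so $\mu(0)\ne0$. Finally, $|\lambda_1|\le|\lambda_1/\lambda_{2n}|\le|\mu|^{-1}$. ∎

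### 5.2 The cone and its translation fields

The obstruction to lifting a representation to $\mathrm{SL}(V)$ lies in $H^2(\Gamma,\mathbb Z/2n)$, and it vanishes on a subgroup of index $2n$. Replace $\Gamma$ by such a subgroup. Then $\mathcal O(-1)$ descends to a $2n$-th root of the canonical bundle of any uniformized fiber. The obstruction to taking a root is topological, so there is a line bundle $\mathcal L$ on $\mathcal W$ with $\mathcal L^{2n}\cong K_{\mathcal W/\Delta}$.

Let $\tilde{\mathcal L}$ be the total space of its pullback to $\tilde{\mathcal W}$, and let $\mathcal C\subset\tilde{\mathcal L}$ be the complement of the zero section. The fibers $\mathcal C_t$ of $\mathcal C\to\Delta$ are connected. We use local coordinates $(z,t)$ on $\tilde{\mathcal W}$, and the fiber coordinate $\lambda$ given by a root of $dz_1\wedge\dots\wedge dz_N$. Then
$$\mathsf e=\lambda\,\partial_\lambda,\qquad\mathrm{vol}=d(\lambda^{2n}\,dz_1\wedge\dots\wedge dz_N)$$
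are a globally defined vector field and a fiberwise volume form on $\mathcal C$. Both are $\Gamma$-invariant.

Call a map to $V$ *homogeneous* if it is linear in $\lambda$. Suppose a homogeneous holomorphic map $\mathcal C_t\to V$ is equivariant for a representation in $\mathrm{SL}(V)$. Its Jacobian with respect to $\mathrm{vol}$ is invariant under $\mathbb C^*$ and $\Gamma$, so it is constant by compactness of $W_t$.

**Lemma 5.3.** *After a base change, there are representations $\rho_t:\Gamma\to\mathrm{SL}(V)$, holomorphic in $t\in\Delta$, and a homogeneous holomorphic map $H:\mathcal C\to V$ with $H_t$ equivariant for $\rho_t$, such that for $t\ne0$ the representation $\rho_t$ is Anosov and $H_t$ is a biholomorphism onto the cone over $\Omega_{\rho_t}$.*

*Proof.* Fix $t\ne0$ and identify $\tilde W_t$ with a domain $\Omega$. As $H_1(\Omega,\mathbb Z)=0$, the only $2n$-th root of $K_\Omega$ is $\mathcal O(-1)$. This gives a homogeneous biholomorphism $H_t$ from $\mathcal C_t$ onto the cone over $\Omega$. Holomorphic functions on $\Omega$ are constant, so $H_t$ is equivariant for a linear lift of the holonomy and has constant Jacobian. Since $\Gamma$ preserves $\mathrm{vol}$, the lift takes values in $\mathrm{SL}(V)$.

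By Lemma 5.2 and (T), there is a sequence $t_k\to0$ along which these lifts, suitably conjugated, converge in $\mathcal R=\mathrm{Hom}(\Gamma,\mathrm{SL}(V))$. Write $\rho_k\to\rho_\infty$.

Homogeneous $\rho$-equivariant maps $\mathcal C_t\to V$ are the sections of $\mathcal L^{-1}\otimes V_\rho$ on $W_t$, where $V_\rho$ is the flat bundle of $\rho$. Apply (G) over $\Delta\times\mathcal R$ near $(0,\rho_\infty)$. These maps are then holomorphically parameterized by an analytic set
$$Y=\{(t,\rho,s):\delta(t,\rho)s=0\}.$$
Their Jacobian is a holomorphic function $J$ on $Y$. Scale the vectors $s_k$ representing $H_{t_k}$ to have length one. A subsequence of $(t_k,\rho_k,s_k)$ converges to a point in the closure of $\{tJ\ne0\}$. By curve selection, there is a holomorphic disc in $Y$ centered at this point, with $tJ\neq0$ away from the center.

Pull back to this disc. Away from the center, the resulting maps have nonzero Jacobian. They do not vanish, because $H=dH(\mathsf e)$. So they induce local biholomorphisms $\tilde W_t\to X$, and Corollary 3.2 finishes the proof. ∎

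The difficulty is that the Jacobian of $H_0$ may vanish. We therefore normalize the *inverse* of the differential instead. For $v\in V$, the fiberwise vector field $(dH)^{-1}(v)$ is meromorphic on $\mathcal C$. Its only possible pole is along $\mathcal C_0$, with order at most the vanishing order of the Jacobian. Let $k\geq 0$ be minimal such that $t^k(dH)^{-1}(v)$ is holomorphic for every $v$, and put
$$F=t^{-k}H,\qquad\partial_v=(dF)^{-1}(v).$$
The fields $\partial_v$ are holomorphic on $\mathcal C$. For $v$ outside a proper subspace of $V$, the field $\partial_v$ is not identically zero on $\mathcal C_0$. By homogeneity,
$$\partial_v=\lambda^{-1}\sum_iY_i(z,t)\,\partial_{z_i}+g(z,t)\,\partial_\lambda\tag{5.2}$$
with $Y_i$ and $g$ holomorphic.

For $t\neq0$, the field $\partial_v$ generates translation by $v$, and $\mathsf e-\partial_v$ generates the homotheties centered at $v$. We will find a zero of $\mathsf e-\partial_v$ on the *central* fiber by following a trajectory of $\partial_v$ to infinity.

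### 5.3 Translates do not escape

Put $t_j=e^{-j}$, for large integers $j$. Let $f_t:\tilde W_t\to\Omega_{\rho_t}$ be induced by $H_t$, and define $\pi_{f_t}$ using a fixed smooth trivialization $\mathcal W\cong M\times\Delta$. A *product chart* is a holomorphic chart $(x,t)\mapsto x_t\in\mathcal C_t$, defined for small $t$ and for $x$ in a coordinate polydisc $Q\subset\mathcal C_0$, with $x_0=x$. In such a chart, define almost everywhere
$$\psi_j:Q\times V\to\overline{\mathbb D},\qquad\psi_j(x,v)=\pi_{f_{t_j}}\big[F(x_{t_j})+jv\big].$$

**Proposition 5.4.** *In some product chart, a subsequence of $\psi_j$ converges pointwise, on a set of positive measure, to a map with values in the open disc $\mathbb D$.*

*Proof. Step 1: a uniform area bound.* Fix a relatively compact polydisc $P\subset Q\times V$. Let $\zeta\mapsto(x(\zeta),v(\zeta))$ be a disc in $P$ parallel to a coordinate axis. Consider the curves
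$$c(\zeta)=[\hat c(\zeta)],\qquad\hat c(\zeta)=\alpha H(x(\zeta)_t)+\beta v(\zeta),\qquad|\alpha|^2+|\beta|^2=1,$$
where $\hat c\not\equiv0$ and $c$ is extended across the zeros of $\hat c$. We claim that $A_{f_t}(c)$ is bounded independently of the disc, of $(\alpha,\beta)$, and of small $t\ne0$.

Cover $D\times\{0\}\subset\tilde{\mathcal W}$ by finitely many relatively compact coordinate polydiscs $(z,t)$. In each, and for each $i$, consider the equations
$$H(z,1,t)\wedge h\,\hat c(\zeta)=0,\qquad z_i=w,$$
in the unknowns $(z,\zeta)$. The parameters are $t$, $\alpha$, $\beta$, $w$, the position of the disc, and $h\in\mathrm{End}(V)$ of norm one. The equations are analytic, including at $t=0$ and at singular $h$, and all variables range in compact semianalytic sets. By (F), the number of isolated solutions is uniformly bounded.

Take $t\neq0$, and take $h$ proportional to $\rho_t(\gamma)^{-1}$. The bound says that, where the map $\gamma^{-1}f_t^{-1}c$ lands in the chart, each of its coordinates takes almost every value a bounded number of times. By the area formula, its Dirichlet integral there is bounded independently of $\gamma$. This proves the claim.

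*Step 2: passage to the limit.* Lemma 4.1 and Fubini's theorem show that $\psi_j\in W^{1,2}(P)$, with
$$\int_{P\cap\{\psi_j\notin\mathbb D_R\}}|d\psi_j|^2\le C_Pe^{-R}\qquad(R\ge0).\tag{5.3}$$
Cover $\mathcal C_0$ by countably many product charts. By Rellich's theorem, a subsequence of $\psi_j$ converges in $L^2_{\rm loc}$ and almost everywhere in each of them. The transition maps between product charts tend smoothly to the identity as $t\to0$. So the limits agree on overlaps and define $\psi:\mathcal C_0\times V\to\overline{\mathbb D}$. Since $F$ and $\pi_{f_t}$ are equivariant and $\rho_t\to\rho_0$, we likewise have
$$\psi(\gamma x,\rho_0(\gamma)v)=\gamma\,\psi(x,v)\quad\text{almost everywhere.}$$

Suppose that $\psi\in\partial\mathbb D$ almost everywhere. Then, for each $R$, the measure of $P\cap\{\psi_j\in\mathbb D_R\}$ tends to zero. Apply Cauchy–Schwarz and (5.3) on this set and on its complement. We get
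$$\limsup_j\int_P|d\psi_j|\le C_P'e^{-R/2}$$
for every $R$. Thus $d\psi=0$ as a distribution. As $\mathcal C_0\times V$ is connected, $\psi$ is constant, and its value is a point of $\partial\mathbb D$ fixed by $\Gamma$. There is no such point. ∎

**Lemma 5.5.** *There are $v\in V$, a holomorphic section $t\mapsto x_t$ of $\mathcal C$ near $t=0$, and points $y_j\in\mathcal C_{t_j}$ for infinitely many $j$, such that*
$$F(y_j)=F(x_{t_j})+jv,$$
*the images of the $y_j$ in $\tilde{\mathcal W}$ converge, and one of the following holds:*

- *(a) the fiber coordinate of $y_j$ tends to infinity;*
- *(b) $y_j$ converges to a point of $\mathcal C_0$ at which $\partial_v\ne0$.*

*Proof.* Work along the subsequence of Proposition 5.4. By Fubini's theorem, we can choose $v$ with $\partial_v\not\equiv0$ on $\mathcal C_0$, and a relatively compact set $E\subset Q$ of positive measure, such that $\psi_j(x,v)$ converges in $\mathbb D$ for all $x\in E$. For $x\in E$ and large $j$, the point
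$$y_j(x)=F_{t_j}^{-1}\big(F(x_{t_j})+jv\big)$$
is then defined. Its images in $\tilde{\mathcal W}$ form a relatively compact sequence, because $p$ is proper.

Suppose that the lemma fails. Then for each $x\in E$ the sequence $y_j(x)$ is relatively compact in $\tilde{\mathcal L}$. It accumulates only on the set $Z\subset\tilde{\mathcal L}_0$ consisting of the zero section and the zeros of $\partial_v$. This set is closed and has measure zero in $\tilde{\mathcal L}_0$. After replacing $E$ by a subset of positive measure, we may assume that all $y_j(x)$, for $j\ge j_0$ and $x\in E$, are defined and lie in one compact set $K$.

Let $\nu_t$ be the measure $|\mathrm{vol}|^2$ on $\tilde{\mathcal L}_t$. Its density is continuous on $\tilde{\mathcal L}$. Choose a neighborhood $O$ of $K\cap Z$ in $\tilde{\mathcal L}$ with $\nu_t(O)<\nu_0(E)/2$ for small $t$. Each $y_j(x)$ eventually lies in $O$, so the measure of $\{x\in E:y_j(x)\in O\}$ tends to $\nu_0(E)$.

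On the other hand, $F_t$ has constant Jacobian and translations of $V$ preserve volume. So $x_{t_j}\mapsto y_j(x)$ is injective and preserves $\nu_{t_j}$. This gives $\liminf\nu_{t_j}(O)\ge\nu_0(E)$, a contradiction. ∎

### 5.4 A fixed point on the central fiber

**Proposition 5.6.** *For $v$ as in Lemma 5.5, the field $\mathsf e-\partial_v$ has a zero on $\mathcal C_0$.*

*Proof.* Write $y_j=(z_j,\lambda_j,t_j)$, in coordinates around the limit of the images of the $y_j$ in $\tilde{\mathcal W}$. We first claim that
$$C^{-1}\le|\lambda_j|\le Cj.\tag{5.4}$$
The lower bound holds in both cases of Lemma 5.5. Suppose that $|\lambda_j|/j\to\infty$ along a subsequence, and follow $-\partial_v$ from $y_j$ for time $j$. By (5.2), $\lambda$ changes by $O(j)$ and $z$ by $O(j/|\lambda_j|)$, so the trajectory stays in the chart. Its endpoint is $x_{t_j}$, because $F_{t_j}$ is injective. But the fiber coordinate of the endpoint tends to infinity, while $x_{t_j}$ converges. This proves (5.4).

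Next we place the $y_j$ on an analytic surface. Let
$$\Sigma^\circ=\{(z,\lambda,t,u):\ tu\ne0,\ \lambda\in\mathbb C^*,\ F(z,\lambda,t)=F(x_t)+v/u\}.$$
Since each $F_t$ with $t\ne0$ is an open embedding, $(t,u)$ maps $\Sigma^\circ$ biholomorphically onto an open subset of $\mathbb C^2$. Recall that $F(z,\lambda,t)=\lambda t^{-k}H(z,1,t)$. Clearing denominators shows that the closure $\Sigma$ of $\Sigma^\circ$, with $\lambda$ allowed to range over $\mathbb P^1$, is an analytic surface. It contains the points $q_j=(y_j,1/j)$.

Resolve $\Sigma$ so that the complement of $\Sigma^\circ$ becomes a divisor with normal crossings. Pass to a subsequence along which $q_j$ converges in the resolution. There are coordinates $(s_1,s_2)$ centered at the limit such that $\{s_1s_2\ne0\}\subset\Sigma^\circ$. Each of $t$, $u$, $\lambda$ is then a unit times a Laurent monomial.

At $q_j$ we have $t=e^{-j}$ and $u=1/j$, so $t$ divides no power of $u$. Hence one coordinate, say $s_1$, divides $t$ but not $u$. Absorbing units, we get
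$$t=s_1^{a}s_2^{b},\qquad u=s_2^{d},\qquad a,d\ge1.$$
This map is $ad$-to-one on $\{s_1s_2\ne0\}$, so $a=d=1$. Therefore $\lambda$ is a unit times $t^lu^{-m}$ for *integers* $l$ and $m$. Thus $|\lambda_j|$ is comparable to $e^{-lj}j^m$, and (5.4) forces $l=0$ and $m\in\{0,1\}$.

On $\Sigma^\circ$, the projection to $\mathcal C$ carries the field $-u^2\,\partial/\partial u$, taken with $t$ fixed, to $\partial_v$. In our coordinates this field is $-s_2^2\partial_{s_2}+bs_1s_2\partial_{s_1}$. Restricting to $s_1=0$, we obtain a curve $y(u)=(z(u),\lambda(u))$ in $\mathcal C_0$, defined for small $u\ne0$, with
$$-u^2y'(u)=\partial_v(y(u)).\tag{5.5}$$
Here $z(u)$ is holomorphic at $0$, and $\lambda(u)$ is a unit times $u^{-m}$.

If $m=0$, then $y_j\to y(0)\in\mathcal C_0$, and (5.5) gives $\partial_v(y(0))=0$. This contradicts Lemma 5.5. So $m=1$, and $\lambda(u)=\lambda_0/u+O(1)$ with $\lambda_0\ne0$. By (5.2), equation (5.5) reads
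$$Y_i(z(u),0)=-u^2\lambda(u)\,z_i'(u),\qquad g(z(u),0)=-u^2\lambda'(u).$$
Letting $u\to0$ gives $Y_i(z(0),0)=0$ and $g(z(0),0)=\lambda_0$. Thus $\partial_v=\mathsf e$ at the point $(z(0),\lambda_0)$ of $\mathcal C_0$. ∎

### 5.5 Linearization

*Proof of Theorem 5.1.* Let $y_0\in\mathcal C_0$ be a zero of $\mathsf e-\partial_v$. On a neighborhood of $y_0$ in $\mathcal C$, the flow $\phi_\theta$ of $i(\mathsf e-\partial_v)$ is defined for real $|\theta|\le4\pi$. It preserves $t$, and for $t\ne0$ it satisfies
$$F\circ\phi_\theta-v=e^{i\theta}(F-v).\tag{5.6}$$
Injectivity of $F_t$ gives $\phi_{2\pi}=\mathrm{id}$ for $t\ne0$, and hence also for $t=0$. So the flow is a circle action near the fixed point $y_0$.

Averaging gives holomorphic coordinates $(w,t)$ centered at $y_0$, with $w\in\mathbb C^{2n}$, in which the circle acts on $w$ by a linear representation independent of $t$. At the fixed points $(0,t)$ with $t\ne0$, equation (5.6) shows that this representation is multiplication by $e^{i\theta}$. Applying (5.6) again, we see that $F-v$ is linear in $w$:
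$$F(w,t)=v+A(t)w .$$
The matrix $A(t)$ is invertible for $t\ne0$, and it is meromorphic at $0$ because $t^kF$ is holomorphic.

Set $F'=A(t)^{-1}F$ on all of $\mathcal C$, shrinking $\Delta$ if necessary. This map is homogeneous and meromorphic, and its only possible pole is along the connected hypersurface $\mathcal C_0$. Near $y_0$, homogeneity gives $F'=dF'(\mathsf e)=dw(\mathsf e)$, which is holomorphic. So there is no pole.

The Jacobian of $F'$ is constant on each $\mathcal C_t$ with $t\ne0$, and by continuity also on $\mathcal C_0$. It is nonzero at $y_0$, where the fiberwise differential of $F'$ is $dw$. Therefore $F'$ is a local biholomorphism on every fiber, and $F'=dF'(\mathsf e)$ never vanishes. Its projectivization is the map (5.1). ∎

## 6. Global uniformization

**Theorem 6.1.** *Let $n\ge3$. If one fiber of a marked family over a connected base is isomorphic to $W_\rho$, then all fibers are uniformized by representations in the component of $\rho$ in $\mathcal A$.*

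*Proof.* Any two points of a connected complex space are joined by a chain of holomorphic discs, so we may take the base to be $\Delta$. The set $U\subset\Delta$ of uniformized fibers is nonempty, and it is open by Theorem 3.3.

The torsor of fiberwise projective connections defines an extension of vector bundles
$$0\to\mathcal P\to\mathcal Q\to\mathcal O\to0$$
on $\mathcal W$. The projective connections on $W_t$ are the sections of $\mathcal Q|_{W_t}$ that map to $1$. For $t\in U$ we have $h^0(W_t,\mathcal P)=0$ and $h^0(W_t,\mathcal Q)=1$. By (G), $h^0(W_t,\mathcal Q)\ge1$ for all $t$, and $h^0(W_t,\mathcal P)=0$ on the complement $\Delta^\circ\supset U$ of a closed discrete set.

It follows that each fiber over $\Delta^\circ$ has a unique projective connection, which depends holomorphically on $t$. Its Weyl tensor vanishes over $U$, and hence over the connected set $\Delta^\circ$.

Let $t_0\in\Delta^\circ$ lie in the closure of $U$. Over a small disc about $t_0$, choose developing maps depending holomorphically on $t$. They descend to $\tilde W_t$ for $t\in U$, and hence for all $t$ in the disc by the identity theorem. Corollary 3.2 and Theorem 4.2 give $t_0\in U$. Thus $U=\Delta^\circ$. Theorem 5.1 applies at each remaining point, so $U=\Delta$.

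By Corollary 3.2 and Theorem 3.3, the resulting map $\Delta\to\mathcal A/G$ is well defined and continuous. Since $G$ is connected, all the representations lie in one component of $\mathcal A$. ∎

*Proof of Theorem A.* Join the two points of the base by a chain of discs. Extend the marking of $W_\rho$ over the discs one at a time, and apply Theorem 6.1 to each. ∎

*Proof of Theorem B.* Part 2 is Theorem 3.3. Part 3 follows from Corollary 3.2, since a marked isomorphism is an equivariant biholomorphism $\Omega_\rho\to\Omega_{\rho'}$.

Smooth local triviality of the Anosov family shows that $M$ is well defined, and that the map $\kappa:\mathcal A_0/G\to\mathcal T(M)$ is continuous. It is injective by part 3. It is open by part 2 and (K).

Let $J$ represent a point in the closure of the image of $\kappa$. Take the Kuranishi family of $(M,J)$ over a small connected base, with the induced marking. By (K), one of its fibers is uniformized by a representation in $\mathcal A_0$. By Theorem 6.1, so is $(M,J)$. The image of $\kappa$ is therefore open, closed and connected. ∎

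## 7. Examples and complements

### 7.1 The Hitchin component

*Proof of Corollary C.* Complex conjugation of $X$ carries $\Omega_\rho$ to $\Omega_{\bar\rho}$. So $\kappa$ intertwines $\rho\mapsto\bar\rho$ with $J\mapsto-J$. By Theorem B, it suffices to show that the Hitchin component is open and closed in the fixed set of conjugation on $\mathcal A_0/G$.

The Hitchin component is a real cell of dimension $d=-\chi(S)\dim_{\mathbb C}G$. Its points are irreducible and have trivial centralizer in $G$; see [Hi], [La] and [DS2, §2]. An element of $G$ conjugating one Hitchin representation to another is therefore real, so the cell injects into $\mathcal A_0/G$. Near its image, $\mathcal A_0/G$ is a complex $d$-manifold [Go], and the fixed set is a real $d$-manifold. By invariance of domain, the cell is embedded as an open subset of the fixed set.

Now let $\rho\in\mathcal A_0$ be a limit of conjugates of Hitchin representations. By (T), real conjugates of these subconverge to a Hitchin representation $\rho'$. It defines the same point of the character variety as $\rho$. Since $\rho'$ is irreducible, $\rho$ is conjugate to it. So the cell is also closed. ∎

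### 7.2 Flag varieties for which uniformization fails

The preimage of $\Omega_\rho$ in $\mathcal F$ is the Kapovich–Leeb–Porti domain of the balanced ideal $\{w\in S_{2n}:w(1)\le n\}$. So $W_\rho^{\mathcal F}$ is among the manifolds considered in [DS1] and [DS2]. We use a degeneration of the tangent bundle of $\mathbb P^{2n-1}$ due to Hwang (see [PS, §6]), which descends to the quotient.

*Proof of Theorem D.* At a line $F_1\subset V$, the tangent space of $X$ is $\mathrm{Hom}(F_1,V/F_1)$. Hence $W_\rho^{\mathcal F}$ is a bundle of flags in $TW_\rho$.

A $G$-Fuchsian representation preserves a symplectic form on $V$, and so it preserves a contact structure on $X$. This gives an exact sequence
$$0\to\mathcal D\to TW_\rho\xrightarrow{\ \theta\ }L\to0,$$
where $L$ pulls back to $\mathcal O(2)$ on $\Omega_\rho$. The bundles
$$E_s=\{(e,l)\in TW_\rho\oplus L:\theta(e)=sl\},\qquad s\in\mathbb C,$$
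form a holomorphic family, with $E_s\cong TW_\rho$ for $s\ne0$ and $E_0=\mathcal D\oplus L$. Let $Y_s$ be the bundle of flags of the given type in $E_s$. Then $Y_s\cong W_\rho^{\mathcal F}$ for $s\ne0$.

In the model of §1.2, the forms vanishing to order $n$ at a fixed nonreal point make up a $\mathbb P^{n-1}\subset\Omega_\rho$. Choose a line $\ell$ in it. The bundle $\mathcal D|_\ell$ has rank and degree both equal to $2n-2$. It splits into line bundles, and one summand $\mathcal D_0$ has degree at most one. Order the summands of $E_0|_\ell$ with $L$ first and $\mathcal D_0$ last. The resulting flags define a map $\sigma:\ell\to Y_0$.

The image of $\sigma$ is fixed pointwise by the $\mathbb C^*$-action that scales $L$. So $\sigma^*TY_0$ is the direct sum of its weight spaces. The part of nonzero weight is $\mathrm{Hom}(L,E_0/E')$, where $E'$ is the smallest member of the flag. This has the direct summand $\mathrm{Hom}(L,\mathcal D_0)$, of negative degree. Hence $\sigma^*TY_0$ is not globally generated.

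If $Y_0$ were covered by a domain in a flag variety, then $\sigma$ would lift to that domain. The tangent bundle of a flag variety is globally generated, so $\sigma^*TY_0$ would be too. This is a contradiction. ∎

The proof of Theorem 5.1 uses translations of the cone over $X$, which are particular to projective space. We leave open whether the analogue of Theorem A holds for Grassmannians and quadrics.
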